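# Nowhere $C^1$ stationary graphs for positive uniformly polyconvex energies

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all $m,n\ge2$ with $(m,n)\ne(2,2)$ we construct a Lipschitz, nowhere $C^1$ map from a cube in $\mathbb R^m$ to $\mathbb R^n$ that is critical for both outer and inner variations of a smooth, positive, uniformly polyconvex energy. We deduce that Allard's regularity theorem and the constancy theorem on Lipschitz graphs both fail for smooth, even, uniformly elliptic integrands. These integrands can be arbitrarily $C^{1,\gamma}$-close to the area, for any $\gamma<1$.

## 1. Introduction

Let $\Omega=(0,1)^m$ and $f\in C^1(\mathbb R^{n\times m})$. A Lipschitz map $u:\Omega\to\mathbb R^n$ is *stationary with multiplicity* $\Theta>0$ if, in the sense of distributions,
$$\operatorname{div}\big(\Theta\,Df(Du)\big)=0,\qquad \operatorname{div}\big(\Theta\,(f(Du)I-Du^TDf(Du))\big)=0. \tag{1.1}$$
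If $\Theta\equiv1$ we call $u$ *stationary*.

Let $\mathbf m(X)$ be the vector of all minors of $X$. We call $f$ *uniformly polyconvex* if $f=g\circ\mathbf m$ with $g$ smooth and $D^2g\ge\varepsilon I$ for some $\varepsilon>0$.

Put $z(X)=\bigwedge_{k=1}^m(e_k,Xe_k)$. Suppose $f=\Psi\circ z$, where $\Psi$ is positively $1$-homogeneous on $\bigwedge_m\mathbb R^{m+n}$. Then (1.1) says that the graph of $u$ with multiplicity $\Theta$ is $\Psi$-stationary in $\Omega\times\mathbb R^n$ as a current, and also as a varifold if $\Psi$ is even [HT, Appendix].

### Previous results

Müller–Šverák [MS] and Székelyhidi [Sz] constructed nowhere $C^1$ solutions of the first equation in (1.1) alone, for quasiconvex and polyconvex $f$ respectively. De Lellis, De Philippis, Kirchheim and Tione [DDKT] asked whether an Allard-type theorem holds for elliptic integrands. They proved that the second equation excludes the $T_N'$ configurations on which such constructions rest.

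Hirsch and Tione [HT] extended this exclusion to variable multiplicity when $f\ge0$. For $m=n=2$ they also constructed a nowhere $C^1$ stationary current. Their example uses a sign-changing integrand and a nonconstant multiplicity, and they note that it cannot be carried out for varifolds.

Regularity is known in the following situations.

- De Rosa and Tione [DT] proved partial regularity of stationary Lipschitz graphs for a class of integrands containing a $C^2$-neighbourhood of the area.
- De Rosa, Firester and Tsiamis [DFT] proved Allard's theorem under the quadratic exposed condition, which also holds in such a neighbourhood. For codimension one, see [Al, FT].
- Guerra and Tione [GT1] treated conformally invariant, frame indifferent integrands on $\mathbb R^{2\times2}$.

In the negative direction, stationary maps are not compact for high-dimensional targets (see [GT1, §1.1]). Strict polyconvexity does not imply the atomic condition [JKL], and a minimizer $\mathbb R^2\to\mathbb R^6$ can have a point singularity [GT2]. None of these results decides partial regularity of stationary maps, for which [GT1] records that no general result is available.

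### New results

**Theorem A.** *Let $m,n\ge2$ and $(m,n)\neq(2,2)$. There are a positive uniformly polyconvex $f\in C^\infty(\mathbb R^{n\times m})$ and a stationary Lipschitz map $u:\Omega\to\mathbb R^n$ such that $Du$ takes finitely many values and is not a.e. constant on any ball. In particular, $u$ is not $C^1$ on any nonempty open set.*

**Theorem B.** *For this map $u$ there are $\varepsilon_0,M>0$ with the following property. For every small $\delta>0$ there are norms $\Psi_\delta,\Psi'_\delta$ on $\bigwedge_m\mathbb R^{m+n}$, smooth away from $0$, such that:*

1. *the graph of $\delta u$ with multiplicity one is a $\Psi_\delta$-stationary varifold;*
2. *the same graph is a $\Psi_\delta'$-stationary varifold with a bounded positive integer multiplicity that is not a.e. constant on any nonempty relatively open subset;*
3. *for $\Psi\in\{\Psi_\delta,\Psi'_\delta\}$, the function $\Psi-\varepsilon_0|\cdot|$ is convex, and $\|\Psi-1\|_{C^k}\le M\delta^{2-k}$ for $k=0,1,2$ on the manifold of unit simple $m$-vectors.*

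Thus, outside the case $m=n=2$, the counterexample of [HT] needs neither a sign change nor a multiplicity, and it exists for varifolds. In particular, the absence of $T_N'$ configurations does not imply regularity.

By Jensen's inequality, (3) implies Almgren's uniform ellipticity. At almost every point of a Lipschitz graph the density is one and the tilt excess tends to zero. Hence (1) answers the question of [DDKT] negatively, already in codimension two. It also shows that the $C^2$-neighbourhood in [DT, DFT] cannot be replaced by a $C^{1,\gamma}$-neighbourhood, even under a fixed ellipticity constant and a fixed $C^2$ bound.

Theorem A is false if $\min(m,n)=1$, by the classical theory of convex integrands. The only case we leave open is $m=n=2$.

### Method

A state $(X,Y,T)=(X,Df,fI-X^TDf)$ satisfies $T+X^TY=fI$. We keep $X$ in a subspace $\mathcal L$ and use oscillations of size $\varepsilon$ in $X$ and of size $1/\varepsilon$ in the $\mathcal L^\perp$-component of $Y$. The polyconvexity inequalities do not see that component. The oscillations nevertheless change $T+X^TY$ by an amount of order one, much as Nash's corrugations change a metric [N]. These splittings have neither endpoint in the target set, so they do not occur in $T'_N$ configurations.

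What remains is a finite-dimensional control system, in which we find a controllable periodic orbit. Fitting $f$ to finitely many points follows [Sz]. The use of stable finite sets, the idea of Lemma 2.2, and the Baire argument follow Kirchheim [K].

## 2. Reduction to a finite set

Let $\mathbb V=\mathbb R^{n\times m}\times\mathbb R^{n\times m}\times\mathbb R^{m\times m}$, with elements $P=(X,Y,T)$. The wave cone of the system $\operatorname{curl}X=0$, $\operatorname{div}Y=0$, $\operatorname{div}T=0$ is
$$\Lambda=\bigcup_{\xi\ne0}\Lambda_\xi,\qquad \Lambda_\xi=\{(c\otimes\xi,D,E):D\xi=0,\ E\xi=0\}.$$
A set is *lamination convex* if it contains $[P,P']$ whenever it contains $P,P'$ and $P'-P\in\Lambda$. The smallest such set containing $\mathcal E$ is denoted $\mathcal E^{lc}$. Each of its points is obtained from finitely many points of $\mathcal E$ through finitely many such segments.

Put $G(P)=T+X^TY$, and write $[X,Y,G]$ for the state $(X,Y,G-X^TY)$. Let $P=[X,Y,G]$ and $P'=[X+C,Y+D,G']$, where $C=c\otimes\xi$ and $D\xi=0$. Direct expansion gives
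$$P'-P\in\Lambda_\xi\iff (G'-G)\xi=\langle Y,C\rangle\xi, \tag{2.1}$$
$$G\big((1-s)P+sP'\big)=(1-s)G+sG'-s(1-s)C^TD\qquad(s\in\mathbb R). \tag{2.2}$$

A finite set $K=\{[X_i,Y_i,f_iI]\}$ is *admissible* if there are linear combinations $L_i$ of $2\times2$ minors such that
$$\phi_i(X_j)<f_j\quad(i\ne j),\qquad\text{where }\ \phi_i(X)=f_i+\langle Y_i,X-X_i\rangle+L_i(X-X_i). \tag{2.3}$$
This is an open condition on the data $(X_i,Y_i,f_i)$.

If $i\ne j$ and $\operatorname{rank}(X_i-X_j)\le1$, adding two of these inequalities gives $\langle Y_i-Y_j,X_i-X_j\rangle>0$. So the $X_i$ are distinct, and no two points of $K$ differ by an element of $\Lambda$.

Let $\max_\sigma$ be the convolution of $y\mapsto\max_i y_i$ with a product of identical even mollifiers supported in $[-\sigma,\sigma]$. It is smooth, convex, symmetric and nondecreasing in each variable. It equals $y_i$ where $y_i$ exceeds all other entries by $2\sigma$. Its first and second derivatives are $O(1)$ and $O(1/\sigma)$.

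**Lemma 2.1.** *Assume (2.3), and let $H_i$ be quadratic forms with $H_i-L_i$ positive definite. There is a uniformly polyconvex $f$ with*
$$f(X_i+Z)=f_i+\langle Y_i,Z\rangle+H_i(Z)+O(|Z|^3)\quad\text{for every }i.$$

*Proof.* Regard $\phi_i$ as an affine function of the vector $z=(X,\dots)$ of minors. For small $\varepsilon$, the form $q_i(Z)=H_i(Z)-L_i(Z)-\varepsilon|D\mathbf m(X_i)Z|^2$ is positive definite. The functions
$$\psi_i(z)=\phi_i(z)+\varepsilon\big(|z-\mathbf m(X_i)|^2-|z|^2\big)+2\varepsilon\Big(\sqrt{\varepsilon^2+q_i(X-X_i)}-\varepsilon\Big)$$
are convex and tend to $\phi_i$ as $\varepsilon\to0$. Let $g=\varepsilon|z|^2+\max_\varepsilon(\psi_1,\psi_2,\dots)$. By (2.3), for small $\varepsilon$ we have $g=\varepsilon|z|^2+\psi_i$ near $\mathbf m(X_i)$. Take $f=g\circ\mathbf m$. ∎

For $|\xi|=1$, $W=(c\otimes\xi,D,E)\in\Lambda_\xi$ and $\zeta\in\mathbb R^m$, define
$$\mathsf w(\zeta,W)=\big(c\otimes\zeta,\ (\xi\cdot\zeta)D-D\zeta\otimes\xi,\ (\xi\cdot\zeta)E-E\zeta\otimes\xi\big).$$
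This map is bilinear, takes values in $\Lambda$, and satisfies $\mathsf w(\xi,W)=W$. Its image spans $\mathbb V$.

**Lemma 2.2.** *Let $\mathcal H$ be lamination convex. If $A\in\mathcal H$, $Q\in\operatorname{int}\mathcal H$ and $Q-A\in\Lambda$, then $(A,Q]\subset\operatorname{int}\mathcal H$.*

*Proof.* Assume $A=0$ and $Q\in\Lambda_\xi$. Let $B\subset\mathcal H$ be a ball centred at $Q$.

If $W_i\in B\cap\Lambda$, $s_i\ge0$ and $\sum_{i\le N} s_i\le1$, then $\sum_{i\le N} s_iW_i\in\mathcal H$. To see this, let $s_N$ range from $0$ to $1-\sum_{i<N}s_i$. One endpoint of the resulting $\Lambda$-segment is in $\mathcal H$ by induction on $N$, and the other is in $B$.

It therefore suffices to show that $Q$ is interior to $\operatorname{conv}(B\cap\Lambda)$. Otherwise some nonzero linear form $\ell$ attains its minimum over $B\cap\Lambda$ at $Q$. The bilinear form $\ell\circ\mathsf w$ then has a local minimum at $(\xi,Q)$. Being harmonic, it vanishes identically. Hence $\ell=0$, a contradiction. ∎

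**Lemma 2.3.** *Let $K$ be admissible, $V\subset\mathbb V$ finite, $\mathcal H=(K\cup V)^{lc}$ and $\mathcal O=\operatorname{int}\mathcal H$. Suppose $\mathcal O\neq\emptyset$ and $\mathcal H=K\cup\mathcal O$. Then there is $W=(Du,Y,T):\Omega\to K$, with $Y$ and $T$ divergence free, which is not a.e. constant on any ball.*

*Proof.* We may assume $V\subset\mathcal O$. A *test field* is a field $w=(D\varphi,Y,T)$ with $\varphi,Y,T\in C_c^\infty(\Omega)$ and $Y,T$ divergence free. Test fields have mean zero. For $\psi\in C_c^\infty(\Omega)$, the field $\mathsf w(\nabla\psi,W)$ is a test field.

For $P\in\mathcal O$, let $e(P)>0$ be the supremum of $\int|w|^2$ over test fields with $P+w\in\mathcal O$ everywhere. Put $e=0$ on $\mathcal H\setminus\mathcal O$. If $P',P''\in\mathcal H$, $P''-P'\in\Lambda_\xi\setminus\{0\}$ and $0<s<1$, we claim that
$$e\big((1-s)P'+sP''\big)\ge(1-s)e(P')+s\,e(P'')+s(1-s)|P''-P'|^2. \tag{2.4}$$

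At most one endpoint lies in $K$, so the open segment lies in $\mathcal O$ by Lemma 2.2. Moving an endpoint outside $\mathcal O$ slightly inward and passing to the limit, we may assume that both lie in $\mathcal O$. Cutting off a rapidly oscillating function of $x\cdot\xi$ gives $\psi$ such that $\nabla\psi$ is uniformly close to $[-s,1-s]\xi$, and equals $-s\xi$ and $(1-s)\xi$ on open sets of measure close to $1-s$ and $s$. Start with $\mathsf w(\nabla\psi,P''-P')$. On disjoint cubes nearly filling these two sets, add rescaled almost optimal test fields for $P'$ and $P''$. This proves (2.4).

By iteration, each $P\in\mathcal H$ is a convex combination $\sum\lambda_iP_i$ of points of $K\cup V$ with
$$e(P)\ge\sum\lambda_i\big(e(P_i)+|P_i-P|^2\big)\ge\gamma(P):=\min\{\min\nolimits_Ve,\ \operatorname{dist}(P,K)^2\}.$$

Fix $P_0\in\mathcal O$. Let $\mathcal X_0$ be the set of fields $P_0+w$ with values in $\mathcal O$, where $w$ is a test field. Its weak $L^2$ closure $\mathcal X$ is compact and metrizable. The lower semicontinuous function $W\mapsto\int|W|^2$ is continuous at each point of a residual subset of $\mathcal X$.

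Let $W$ be such a point, and take $W_j\in\mathcal X_0$ with $W_j\rightharpoonup W$. A test field allowed at $P$ is also allowed near $P$, and $W_j$ has compact range in $\mathcal O$. Adding rescaled test fields on a fine grid of cubes therefore gives $W_j'\in\mathcal X_0$ with
$$W_j'\rightharpoonup W,\qquad\int|W_j'-W_j|^2\ge\tfrac12\int\gamma(W_j)-\tfrac1j .$$
Both sequences converge strongly, by the choice of $W$. Thus $\gamma(W)=0$ a.e., that is, $W\in K$ a.e.

Finally, the fields that are constant on a given ball form a closed subset of $\mathcal X$. It is nowhere dense, since elements of $\mathcal X_0$ can be perturbed inside the ball. Apply Baire's theorem with a countable base of balls. ∎

Sections 3–6 prove the following.

**Proposition 2.4.** *For $(m,n)=(2,3)$ and $(m,n)=(3,2)$ there are sets $K,V$ satisfying the hypotheses of Lemma 2.3.*

*Proof of Theorem A.* In these two cases take $W$ from Lemma 2.3. For larger $m$ or $n$, let $u$ be independent of the new variables and have zero new components. Pad $X_i,Y_i$ with zeros and replace $T_i$ by $\operatorname{diag}(T_i,f_iI)$. This preserves admissibility and the divergence constraints.

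Lemma 2.1 gives $f$ with $f(X_i)=f_i$ and $Df(X_i)=Y_i$. Then $Df(Du)=Y$ and $f(Du)I-Du^TDf(Du)=T$, so $u$ is stationary. Since $f$ is bounded below, adding a constant makes it positive. This does not affect stationarity. ∎

## 3. Two subspaces and a reduced system

In each case we define a compact set $\mathcal R$ of rank-one matrices, and for each $C\in\mathcal R$ a matrix $D_C$. We then put
$$\mathcal L=\operatorname{span}\mathcal R,\qquad N_C=C^TD_C,\qquad \mathcal N=\operatorname{span}\{N_C:C\in\mathcal R\}.$$

**Case I: $m=2$, $n=3$.** Fix pairwise independent $\xi_1,\xi_2,\xi_3\in\mathbb R^2$. Let
$$C_k=e_k\otimes\xi_k,\qquad\mathcal R=\{\pm C_1,\pm C_2,\pm C_3\},\qquad D_{\pm C_k}=\pm e_k\otimes\xi_k^\perp.$$
Then $N_{C_k}=\xi_k\otimes\xi_k^\perp$, and $\mathcal N$ is the space of traceless matrices.

**Case II: $m=3$, $n=2$.** Let $c(\theta)=(\cos\theta,\sin\theta)$ and $\xi(\theta)=(\cos2\theta,\sin2\theta,1)$. Let $\mathcal R$ consist of the matrices $C(\theta)=c(\theta)\otimes\xi(\theta)$, and set
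$$D_{C(\theta)}=\begin{pmatrix}-\cos\theta&-\sin\theta&\cos\theta\\ \sin\theta&-\cos\theta&\sin\theta\end{pmatrix}.$$
With $J=\operatorname{diag}(-1,-1,1)$, one computes
$$D_{C(\theta)}\,\xi(\varphi)=2\sin(\theta-\varphi)\,c'(\varphi),\qquad N_{C(\theta)}=\xi(\theta)\otimes J\xi(\theta).$$
The entries of $C(\theta)$ span the trigonometric polynomials with frequencies $1$ and $3$. So $\dim\mathcal L=4$, and $\mathcal L^\perp$ consists of the multiples of the matrices $D_{C(\theta)}$. The space $\mathcal N$ is the five-dimensional space of traceless $G$ with $GJ$ symmetric.

For $k=1,2,3$ put $C_k=C((k-1)\pi/3)$ and $\xi_k=\xi((k-1)\pi/3)$. Complete these to a basis of $\mathcal L$ by $C_4=\sqrt3\,C'(0)-C_2-C_3$. Under the linear identification $C(\theta)\leftrightarrow(e^{i\theta},e^{3i\theta})$ of $\mathcal L$ with $\mathbb C^2$,
$$C_4\leftrightarrow(0,3\sqrt3\,i). \tag{3.1}$$

In both cases we identify $\mathcal L$ and $\mathcal L^*$ with $\mathbb R^{m+1}$ through the basis $(C_k)$ and its dual.

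**Lemma 3.1.** *Let $C=c\otimes\xi\in\mathcal R$.*

(a) *The matrices $D_{C_1},\dots,D_{C_n}$ form a basis of $\mathcal L^\perp$, and $\{D\in\mathcal L^\perp:D\xi=0\}=\mathbb RD_C$.*

(b) *If $\gamma\in\mathcal L^*$ and $\gamma(C)=0$, there is $D$ with $D\xi=0$ and $D|_{\mathcal L}=\gamma$. It is unique modulo $D_C$.*

(c) *There are $B_1,\dots,B_m\in\mathcal R$, depending continuously on $C$, such that $C,B_1,\dots,B_m$ is a basis of $\mathcal L$ and $N_{B_1}\xi,\dots,N_{B_m}\xi$ is a basis of $\mathbb R^m$.*

(d) *On $\{a_1C_1+a_2C_2+a_3C_3\}$, each product $a_ja_k$ with $j\neq k$ is a linear combination of $2\times2$ minors.*

*Proof.* Part (a) follows from the formulas above.

For (b), the space $\{D:D\xi=0\}$ has dimension $n(m-1)=m+1$. Restriction to $\mathcal L$ maps it into the $m$-dimensional space $\{\gamma:\gamma(C)=0\}$, with kernel $\mathbb RD_C$.

For (c), take the other two $C_k$ in Case I, and $B_j=C(\theta+j\pi/4)$ in Case II. In Case II we use the identity $N_{C(\varphi)}\xi(\theta)=2\sin^2(\theta-\varphi)\xi(\varphi)$, and the fact that a nonzero binary form of degree $d$ has at most $d$ projective zeros.

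For (d), use the minor of rows $j,k$ in Case I. In Case II use $\det(X\xi^j,X\xi^k)$, where $(\xi^k)$ is the basis dual to $(\xi_k)$. ∎

Let $F$ be the restriction to $\mathcal L$ of a uniformly polyconvex function, to be chosen in Section 4. Define
$$\mathcal S=\{P\in\mathbb V:X\in\mathcal L\},\qquad \mathcal K=\{[a,Y,F(a)I]:a\in\mathcal L,\ Y|_{\mathcal L}=DF(a)\}.$$
Since $\min(m,n)=2$, the tangent plane inequality for the convex function of the minors shows:
$$\text{every finite subset of $\mathcal K$ with distinct $X$-components is admissible.} \tag{3.2}$$
The $\mathcal L^\perp$-component of $Y$ is unrestricted in $\mathcal K$.

The *reduced space* and the projection onto it are
$$\mathcal B=\mathcal L\times\mathcal L^*\times(\mathbb R^{m\times m}/\mathcal N),\qquad \pi[X,Y,G]=(X,Y|_{\mathcal L},\overline G),$$
where a bar denotes the class modulo $\mathcal N$.

Let $p=(a,\alpha,g)\in\mathcal B$ and $C=c\otimes\xi\in\mathcal R$. Since $F$ is uniformly convex on rank-one lines, there is a unique $s=s_C(p)$ with
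$$DF(a+sC)(C)=\alpha(C).$$
It depends smoothly on $(p,C)$. Put $\hat a=a+sC$ and $\hat\alpha=DF(\hat a)$. Choose $D$ with $D\xi=0$ and $D|_{\mathcal L}=\hat\alpha-\alpha$. For $t\ge0$ define $\Phi_{C,t}(p)=(a^+,\alpha^+,g^+)$ by
$$\begin{aligned}a^+&=(1+t)a-t\hat a,\qquad \alpha^+=(1+t)\alpha-t\hat\alpha,\\ g^+&=(1+t)g-tF(\hat a)\overline I+t(1+t)s\,\overline{C^TD}.\end{aligned} \tag{3.3}$$
By Lemma 3.1(b), this does not depend on the choice of $D$.

The map (3.3) leaves $\hat a$ unchanged. It multiplies each of $a-\hat a$, $\alpha-\hat\alpha$ and $g-F(\hat a)\overline I-s\,\overline{C^TD}$ by $1+t$. Therefore
$$\Phi_{C,0}=\mathrm{id},\qquad\Phi_{C,t'}\circ\Phi_{C,t}=\Phi_{C,(1+t)(1+t')-1}. \tag{3.4}$$

We need coordinates for $g=\overline G$. In Case I it is determined by $h=\operatorname{tr}G/m$. In Case II it is determined by $h$ and the skew matrix $r=GJ-(GJ)^T$.

In Case II, $C^TD=\xi\otimes D^Tc$. Here $D^Tc\in\xi^\perp=\operatorname{span}(J\xi,J\xi')$ and $D^Tc\cdot\xi'=\langle D,C'(\theta)\rangle$. Also $J\xi\cdot\xi'=0$ and $J\xi'\cdot\xi'=-4$. So the last equation in (3.3) reads
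$$h^+=(1+t)h-tF(\hat a),\qquad r^+=(1+t)r+t(1+t)s\,(\hat\alpha-\alpha)(C'(\theta))\,\nu(\theta), \tag{3.5}$$
where $\nu=\frac14(\xi'\otimes\xi-\xi\otimes\xi')$. Only the first equation is present in Case I.

The entries of $\nu$ span $1,\cos2\theta,\sin2\theta$. We express $r$ in the basis $\nu(0),\nu(\pi/3),\nu(2\pi/3)$. The cyclic shift $\Pi$ of this basis satisfies $\Pi\nu(\theta)=\nu(\theta+\pi/3)$.

## 4. A controllable periodic orbit

We write the formulas for Case II. For Case I, delete all fourth coordinates, the variable $r$ and the parameter $\theta$.

Let $S(a_1,a_2,a_3,a_4)=(-a_3,a_1,a_2,-a_4)$. Then $S^3=-I$ and $S\mathcal R=\mathcal R$. In Case II, (3.1) gives $SC(\theta)=C(\theta+\pi/3)$. Let $S$ act on $\mathcal B$ by $(a,\alpha,h,r)\mapsto(Sa,S\alpha,h,\Pi r)$. Conjugating $\Phi_{C,t}$ by $S$ replaces $C$ by $SC$ and $F$ by $F\circ S^{-1}$.

For $i\in\mathbb Z/6$ set
$$a^i=S^i(3,1,1,0),\qquad\alpha^i=S^i(1,-5,0,0).$$
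With $L(a)=-\frac32a_1a_2-a_2a_3$ we have:

| $j$ | $a^j-a^0$ | $\alpha^0(a^j-a^0)$ | $L(a^j-a^0)$ | sum |
|---|---|---|---|---|
| 1 | $(-4,2,0,0)$ | $-14$ | $12$ | $-2$ |
| 2 | $(-4,-2,2,0)$ | $6$ | $-8$ | $-2$ |
| 3 | $(-6,-2,-2,0)$ | $4$ | $-22$ | $-18$ |
| 4 | $(-2,-4,-2,0)$ | $18$ | $-20$ | $-2$ |
| 5 | $(-2,0,-4,0)$ | $-2$ | $0$ | $-2$ |

By symmetry and Lemma 3.1(d), condition (2.3) holds for $X_i=a^i$, $Y_i|_{\mathcal L}=\alpha^i$ and $f_i=0$. For every large $\kappa$, Lemma 2.1 therefore provides $F$ with
$$F(a^i)=0,\qquad DF(a^i)=\alpha^i,\qquad D^2F(a^i)=S^i(\kappa I+e_1\otimes e_4+e_4\otimes e_1)S^{-i}.$$

Define $p_0\in\mathcal B$ by $a=(1,1,1,0)$, $\alpha=(1,-2,-1,0)$, $h=0$, and the following choice of $r$. For $C=C_1$ and $t=1$ we have $s=2$ and $\hat a=a^0$. Hence
$$a^+=(-1,1,1,0)=Sa,\qquad\alpha^+=(1,1,-2,0)=S\alpha,\qquad h^+=0.$$
Moreover $r^+-2r$ is a constant independent of $\kappa$. Since $2-\Pi$ is invertible, there is a unique $r$ with $r^+=\Pi r$, and we take this one.

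The points $p_i=S^ip_0$ then form a periodic orbit:
$$\Phi_{S^iC_1,1}(p_i)=p_{i+1}.$$
The six arcs $\{\Phi_{S^iC_1,t}(p_i):0\le t\le1\}$ form a closed curve. On it, $s_{C_k}$ takes the value $2$ at $p_{k-1}$ and the value $-2$ at $p_{k+2}$. Thus
$$\text{each of $s_{C_1},s_{C_2},s_{C_3}$ has a zero on this closed curve.} \tag{4.1}$$

**Lemma 4.1.** *If $\kappa$ is large, there is $\rho>0$ such that every $p$ with $|p-p_0|\le3\rho$ is sent to $p_0$ by a composition of twelve maps $\Phi_{C,t}$, with $C\in\mathcal R$ and $t\in[0,2]$.*

*Proof.* We linearize $S^{-1}\Phi_{C(\theta),t}$ at $(p,t,\theta)=(p_0,1,0)$, regarding $t$ and $\theta$ as controls. Suppose this linear system is controllable. Since $\dim\mathcal B\le12$, the endpoint of twelve steps along the orbit then has surjective differential with respect to the controls. The implicit function theorem gives the claim. Controllability is an open condition, so it suffices to prove it in the limit $\kappa\to\infty$, in suitable variables.

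Use the variables
$$x=\delta a,\quad v_k=\frac{\delta\alpha_k}\kappa-x_k\ \ (k\le3),\quad y=\delta h,\quad w=\delta\alpha_4-\kappa x_4,\quad\varrho=\frac{\sqrt3}{4\kappa}\delta r,$$
and the controls $\tau=2\,\delta t$, $\vartheta=2\,\delta\theta/\sqrt3$. Put $d=\sqrt3\,C'(0)=(0,1,1,1)$. Then
$$\hat x:=\delta\hat a=x+\delta s\,e_1+\vartheta d,\qquad\delta\hat\alpha=\kappa\hat x+\hat x_4e_1+\hat x_1e_4 .$$
Differentiating $(\hat\alpha-\alpha)(C)=0$ gives $\delta s=v_1+O(1/\kappa)$. As $\kappa\to\infty$, the linearization of (3.3) and (3.5) therefore converges to
$$\begin{aligned}v^+&=2v+\tau e_1,\\ x^+&=x-(v_1+\tau)e_1-\vartheta d,\\ y^+&=2y-\hat x_1+5\hat x_2,\\ w^+&=2w-\hat x_1,\\ \varrho^+&=2\varrho+(3\vartheta-v_2-v_3)e_1,\end{aligned}$$
where now $\hat x=x+v_1e_1+\vartheta d$.

The Hautus criterion [H] says that a pair $(\mathsf A,\mathsf B)$ is controllable if and only if $(\mathsf A-\lambda,\mathsf B)$ is onto for every $\lambda\in\mathbb C$. So we must show that the following linear map of $(v,x,y,w,\varrho,\tau,\vartheta)$ is onto:
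$$\begin{aligned}R_1&=(2-\lambda S)v+\tau e_1,\\ R_2&=(1-\lambda S)x-(v_1+\tau)e_1-\vartheta d,\\ R_3&=(2-\lambda)y-\hat x_1+5\hat x_2,\\ R_4&=(2+\lambda)w-\hat x_1,\\ R_5&=(2-\lambda\Pi)\varrho+(3\vartheta-v_2-v_3)e_1.\end{aligned}$$

The map $R_1$ is onto, since $e_1$ is cyclic for $S$ on $\mathbb C^3$. It vanishes for
$$v=(4,2\lambda,\lambda^2),\qquad\tau=-8-\lambda^3. \tag{4.2}$$

The map $R_2$ is onto on $\ker R_1$. This is clear if $\lambda^3\ne-1$. If $\lambda^3=-1$, then (4.2) gives $v_1+\tau=-3$. The image is thus an $S$-invariant subspace containing $e_1$ and $d$, so it is the whole space.

It remains to consider $(R_3,R_4,R_5)$ on $\ker R_1\cap\ker R_2$. The free variables $y,w,\varrho$ give surjectivity unless $\lambda=-2$ or $\lambda^3=8$. For these values we use two elements of the kernel, both with $y,w,\varrho$ equal to zero:

- (i) $v,\tau$ as in (4.2), $\ \vartheta=0$, $\ x=-\frac{4+\lambda^3}{1+\lambda^3}(1,\lambda,\lambda^2,0)$;
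- (ii) $v=0$, $\ \tau=0$, $\ \vartheta=1+\lambda^3$, $\ x=(1+\lambda S+\lambda^2S^2)d$. Here $\hat x_1=-\lambda-\lambda^2$ and $\hat x_2=2-\lambda^2+\lambda^3$.

If $\lambda=-2$, only $R_4$ is in question, and (ii) gives $R_4=2$.

If $\lambda^3=8$ and $\lambda\neq2$, only $R_5$ is in question. Element (ii) gives $R_5=27e_1$, which is cyclic for $\Pi$.

If $\lambda=2$, we must control $R_3$ and the sum of the entries of $R_5$. This pair equals $(-16,-8)$ for (i) and $(36,27)$ for (ii). These vectors are independent.

In Case I only $R_1,R_2,R_3$ occur, with $\vartheta=0$. The vector $e_1$ suffices for $R_2$, and (i) suffices for $R_3$. ∎

From now on $\kappa$, $F$ and $\rho$ are fixed.

## 5. Lifting the reduced system

For $P\in\mathcal S$, let $\beta(P)\in\mathbb R^n$ be the coordinates of the $\mathcal L^\perp$-component of $Y$ in the basis $D_{C_1},\dots,D_{C_n}$. We use the maximum norm for $\beta$. Call $P$ *clean* if $G(P)\perp\mathcal N$. A clean state is determined by $(\pi(P),\beta(P))$, and depends continuously on this pair.

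**Splitting.** Let $P=[a,Y,G]\in\mathcal S$ and $\alpha=Y|_{\mathcal L}$. Let $B=c\otimes\zeta\in\mathcal R$, $\varepsilon>0$ and $\sigma\in\mathbb R$. Let $\Gamma$ be a matrix with $\Gamma\zeta=\varepsilon\alpha(B)\zeta$. By (2.1) and (2.2), $P$ is the midpoint of the $\Lambda$-segment with endpoints
$$P_\pm=\Big[a\pm\varepsilon B,\ \ Y\pm\frac\sigma\varepsilon D_B,\ \ G\pm\Gamma+\sigma N_B\Big]. \tag{5.1}$$
The component $\alpha$ is unchanged, and $\pi(P_\pm)$ does not depend on $\sigma$.

**Cleaning.** Apply (5.1) with $\Gamma=\varepsilon\alpha(B)I$ successively for a fixed finite family of $B$ whose $N_B$ form a basis of $\mathcal N$. Since $I\perp\mathcal N$, we can choose the numbers $\sigma$ so that all resulting states are clean. If $\pi(P)$ and $G(P)$ are bounded, this changes $\pi$ by $O(\varepsilon)$ and $Y$ by $O(1/\varepsilon)$.

**Shifts.** For $B\in\mathbb R^{n\times m}$ put $\Sigma_B[X,Y,G]=[X+B,Y,G]$. This is an affine map of $\mathbb V$ whose linear part preserves each $\Lambda_\xi$. So it commutes with taking lamination hulls.

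**Two relations.** Let $P\in\mathcal S$ and $\mathcal E\subset\mathcal S$. Write $P\to\mathcal E$ if for every finite $Z\subset\mathcal L$ there is a finite $K\subset\mathcal K$, whose elements have distinct $X$-components outside $Z$, such that
$$P\in(K\cup\mathcal E)^{lc}.$$
Write $P\xrightarrow{B}\mathcal E$ if the same holds with this inclusion replaced by
$$P\in(K_\delta\cup\Sigma_{\delta B}\mathcal E)^{lc}\quad\text{for all small }\delta>0.$$
Here $K_\delta=\{A_\delta:A\in K\}$ is some family with $G(A_\delta)\in\mathbb RI$ and $\lim_{\delta\to0}A_\delta=A$.

If $P\to\mathcal E$ and $P'\to\mathcal E'$ for all $P'\in\mathcal E$, then $P\to\mathcal E'$. Indeed, only finitely many $P'$ are needed, and we can treat them in turn, enlarging $Z$ each time. In the same way, if $P\to\mathcal E$ and $P'\xrightarrow{B}\mathcal E'$ for all $P'\in\mathcal E$, then $P\xrightarrow{B}\mathcal E'$.

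**Lemma 5.1 (one step).** *For each compact subset of $\mathcal B$ there is $M$ with the following property. Let $P$ be clean, with $p=\pi(P)$ in this compact set. Let $C=c\otimes\xi\in\mathcal R$, $t\in[0,2]$, $b\in\mathbb R$ and $0<\varepsilon\le\varepsilon'\le1$. Let $\mathcal E$ be the set of clean states $P'$ satisfying*
$$|\pi(P')-\Phi_{C,t}(p)|\le M\varepsilon', \tag{5.2}$$
$$|Y(P')-Y(P)+(1+\chi)bD_C|\le \frac M\varepsilon\quad\text{for some }\ |\chi|\le M\,\frac{|s_C(p)|+\varepsilon}{\varepsilon'}. \tag{5.3}$$
*Then $P\to\mathcal E$. Moreover, $P\xrightarrow{B}U$ for every $B\in\mathbb R^n\otimes\xi$ and every relatively open $U\subset\mathcal S$ containing $\mathcal E$.*

*Proof.* Write $P=[a,Y,G]$ and $\alpha=Y|_{\mathcal L}$. All implicit constants below are independent of $\beta(P)$, $b$, $\varepsilon$, $\varepsilon'$ and $Z$. Since $P$ is clean, $G=O(1)$.

*Step 1: preparation.* Take $B_1,\dots,B_m$ from Lemma 3.1(c). For $\omega\in\{\pm1\}^m$ and $\tilde\varepsilon\in[\varepsilon/2,\varepsilon]$, put
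$$a_\omega=a+\tilde\varepsilon\sum_j\omega_jB_j .$$
The lines $a_\omega+\mathbb RC$ are pairwise disjoint. They miss $Z$ for all but finitely many $\tilde\varepsilon$; fix such a value. Set
$$\mu_\omega=\min_{s}\big(F(a_\omega+sC)-s\,\alpha(C)\big).$$
For a shorter word $\omega$, let $\mu_\omega$ be the average of these numbers over the extensions of $\omega$. All the $\mu_\omega$ differ from one another by $O(\varepsilon)$. By Lemma 3.1(c) there are $\sigma_j=O(1)$ with
$$G\xi+\sum_j\sigma_jN_{B_j}\xi=\mu_\emptyset\,\xi .$$

Apply (5.1) in $m$ rounds, using $B_j,\tilde\varepsilon,\sigma_j$ in round $j$. The direction $\zeta$ of $B_j$ is uniformly transversal to $\xi$. At the node $\omega$ we can therefore choose $\Gamma=O(\varepsilon)$ with the additional property
$$\Gamma\xi=\tfrac12(\mu_{\omega+}-\mu_{\omega-})\xi.$$
These contributions telescope. We obtain $2^m$ states $P_\omega=[a_\omega,Y_\omega,G_\omega]$ whose lamination hull contains $P$, and
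$$G_\omega\xi=\mu_\omega\xi,\qquad Y_\omega|_{\mathcal L}=\alpha,\qquad \pi(P_\omega)=p+O(\varepsilon),\qquad G_\omega=O(1),\qquad Y_\omega=Y+O(1/\varepsilon).$$

*Step 2: splitting off a point of $\mathcal K$.* Fix $\omega$ and put $t'=t+\varepsilon>0$. Let $s,\hat a,\hat\alpha$ be the quantities in (3.3) for $\pi(P_\omega)$. Then $|s|\le|s_C(p)|+O(\varepsilon)$. Choose $D^0=O(1)$ with $D^0\xi=0$ and $D^0|_{\mathcal L}=\hat\alpha-\alpha$. Define
$$A=\Big[\hat a,\ Y_\omega+D^0+\frac b{t'}D_C,\ F(\hat a)I\Big]\in\mathcal K,\qquad Q=(1+t')P_\omega-t'A .$$
As $\omega$ varies, the points $\hat a$ are distinct and lie outside $Z$.

Since $\mu_\omega=F(\hat a)-s\alpha(C)$, (2.1) gives $A-P_\omega\in\Lambda_\xi$. Thus $P_\omega$ lies on the $\Lambda$-segment $[A,Q]$. By (2.2),
$$\pi(Q)=\Phi_{C,t'}(\pi(P_\omega)),\qquad Y(Q)=Y_\omega-t'D^0-bD_C,\qquad G(Q)=(1+t')sb\,N_C+O(1).$$

*Step 3: cleaning.* Apply (5.1) to $Q$ with the matrix $C$, amplitude $\varepsilon'$, $\sigma=-(1+t')sb$ and $\Gamma=\varepsilon'\alpha(C)I$. This changes $\pi$ by $O(\varepsilon')$ and $Y$ by $\pm(1+t')sb\,D_C/\varepsilon'$. Afterwards $G=O(1)$. Now clean with amplitude $\varepsilon$. The resulting states satisfy (5.2) and (5.3). Hence $Q\in\mathcal E^{lc}$, and $P\to\mathcal E$.

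*Step 4: the shifted statement.* For $B\in\mathbb R^n\otimes\xi$, define
$$A_\delta=\Big[\hat a-\frac\delta{t'}B,\ \ Y(A),\ \ \Big(F(\hat a)-\frac\delta{t'}\langle Y_\omega,B\rangle\Big)I\Big],\qquad Q_\delta=(1+t')P_\omega-t'A_\delta .$$
By (2.1) we still have $A_\delta-P_\omega\in\Lambda_\xi$. The states $\Sigma_{-\delta B}Q_\delta$ lie in $\mathcal S$ and converge to $Q\in U^{lc}$. The set $U^{lc}$ is relatively open in $\mathcal S$, because a finite system of segments can be translated. So $Q_\delta\in(\Sigma_{\delta B}U)^{lc}$ for small $\delta$. ∎

Each step may increase $\beta$. The next lemma uses the zeros in (4.1) to reduce it again.

**Lemma 5.2 (recurrence).** *There are a nonempty compact set $\mathcal C\subset\mathcal S$ and a relatively open set $\mathcal W\supset\mathcal C$ with the following property. If $P\in\mathcal W$, if $U\supset\mathcal C$ is relatively open, and if $B\in\mathbb R^n\otimes\xi_j$ for some $j\le m$, then $P\xrightarrow{B}U$.*

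*Proof.* First let $P$ be clean with $|\pi(P)-p_0|\le3\rho$. Form a list of steps $(C,t)$ as follows.

1. Steer $\pi(P)$ to $p_0$ by Lemma 4.1.
2. For each $k=1,\dots,n$, go once around the periodic orbit. Using (3.4) and (4.1), pause at a zero of $s_{C_k}$ and insert the step $(C_k,0)$. Call it the $k$-th *reset*.
3. Finish with the step $(C_j,0)$.

The length $N$ of the list is independent of $P$. The corresponding trajectory in $\mathcal B$ stays in a fixed compact set and ends at $p_0$.

Let $\eta>0$ be small, and put $\varepsilon_i=\eta^{N+1-i}$ for $0\le i\le N$. At step $i$, apply Lemma 5.1 with $(\varepsilon,\varepsilon')=(\varepsilon_{i-1},\varepsilon_i)$ to every state produced by the previous step. At the $k$-th reset let $b$ be the current value of $\beta_k$. At all other steps let $b=0$.

The maps $\Phi_{C,t}$ are uniformly locally Lipschitz. By (5.2) and induction, the projections of the states after step $i$ lie within $O(\varepsilon_i)$ of the trajectory. So if step $i$ is a reset, then $|s_C|=O(\varepsilon_{i-1})$ there, and $|\chi|=O(\eta)$ in (5.3). Take $\eta$ so small that $|\chi|\le\frac12$ at the resets and the final error is at most $\rho$.

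By (5.3), the $k$-th reset replaces $\beta_k$ by $-\chi\beta_k$, up to an error $O(1/\varepsilon_0)$. All other changes of $\beta$ are $O(1/\varepsilon_0)$. Hence every final state $P'$ satisfies
$$|\pi(P')-p_0|\le\rho,\qquad|\beta(P')|\le\tfrac12|\beta(P)|+M_\eta, \tag{5.4}$$
with $M_\eta$ independent of $P$.

Let $G_{\mathcal N}$ be the orthogonal projection of $G$ on $\mathcal N$, and put
$$\begin{aligned}\mathcal C&=\{P\text{ clean}:|\pi(P)-p_0|\le\rho,\ |\beta|\le R\},\\ \mathcal W&=\{P\in\mathcal S:|\pi(P)-p_0|<2\rho,\ |\beta|<R+1,\ |G_{\mathcal N}|<1\}.\end{aligned}$$
For small $\eta$, independent of $R$, cleaning a point of $\mathcal W$ with amplitude $\eta$ gives states with $|\pi-p_0|\le3\rho$ and $|\beta|\le R+O(1/\eta)$. Fix $\eta$ and then take $R$ large. By (5.4), all final states lie in $\mathcal C$. Compose the relations, using the second assertion of Lemma 5.1 at the last step. ∎

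## 6. Proof of Proposition 2.4

The set $\Lambda\cap\mathcal S$ spans $\mathcal S$. So we can cover $\mathcal C$ by finitely many relatively open parallelepipeds with edges in $\Lambda$ and vertices in $\mathcal W$. Let $V_0$ be the set of their vertices and $U_0$ their union. Then $U_0\subset V_0^{lc}$. Choose a relatively open $U$ with $\mathcal C\subset U\Subset U_0$.

Let
$$\mathcal G=\Big\{\sum_{j=1}^mc_j\otimes\xi_j:\ c_j\in\{-1,0,1\}^n\Big\}.$$
For $B\in\mathcal G\setminus\{0\}$, let $B'$ be obtained from $B$ by deleting one nonzero summand. Put $0'=0$.

Lemma 5.2 gives $P\xrightarrow{B'-B}U$ for each $(B,P)\in\mathcal G\times V_0$. Choose the corresponding sets $K^{B,P}\subset\mathcal K$ one after another, so that all their $X$-components are distinct. Their union is admissible by (3.2). Define
$$K=\bigcup_{B,P}\Sigma_{\delta B}K^{B,P}_\delta,\qquad V=\bigcup_{B\in\mathcal G}\Sigma_{\delta B}V_0,\qquad\mathcal H=(K\cup V)^{lc},\qquad\mathcal O=\operatorname{int}\mathcal H .$$
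For small $\delta>0$ the set $K$ is still admissible, and
$$\Sigma_{\delta B}V_0\subset(K\cup\Sigma_{\delta B'}U)^{lc}\qquad(B\in\mathcal G). \tag{6.1}$$

We first show that $U\subset\mathcal O$. If $\delta$ is small, then for all $Q\in U$ and $B\in\mathcal G$,
$$Q+(\delta B,0,0)=\Sigma_{\delta B}\big(Q+(0,0,\delta B^TY(Q))\big)\in\Sigma_{\delta B}U_0\subset\mathcal H .$$
Since $\xi_1,\dots,\xi_m$ is a basis, $\operatorname{conv}\mathcal G$ is a parallelepiped with rank-one edges and is a neighbourhood of $0$ in $\mathbb R^{n\times m}$. Thus $\mathcal H$ contains $U+(\delta\operatorname{conv}\mathcal G)\times\{0\}\times\{0\}$, which is a neighbourhood of $U$ in $\mathbb V$.

Next, $K\cup\mathcal O$ is lamination convex. This follows from Lemma 2.2, because no two points of $K$ differ by an element of $\Lambda$.

Now (6.1) with $B=0$ gives $V_0\subset K\cup\mathcal O$. Suppose $\Sigma_{\delta B'}V_0\subset K\cup\mathcal O$. Then $\Sigma_{\delta B'}U\subset K\cup\mathcal O$, since $U\subset V_0^{lc}$. So (6.1) gives $\Sigma_{\delta B}V_0\subset K\cup\mathcal O$. By induction on the number of summands, $V\subset K\cup\mathcal O$.

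Hence $\mathcal H=K\cup\mathcal O$ with $\mathcal O\neq\emptyset$. This proves Proposition 2.4 and completes the proof of Theorem A. ∎

## 7. Proof of Theorem B

Let $X_i,Y_i,T_i,f_i,\phi_i$ be the data from the proof of Theorem A. For part (1) put $\Theta_i=1$. For part (2) put $\Theta_i=1+i/\lceil\delta^{-3}\rceil$.

The coordinates of $z(X)$ are $1$ and, up to sign, the minors of $X$. So there are linear forms $\ell_i$ on $\bigwedge_m\mathbb R^{m+n}$ with
$$\Theta_i\,\ell_i(z(X))=1+\eta\delta^2\phi_i(X/\delta)=1+\eta\big(\delta^2\phi_i(0)+\delta\langle D\phi_i(0),X\rangle+L_i(X)\big).$$
Put $z_i=z(\delta X_i)/|z(\delta X_i)|$ and
$$q_i^\pm(z)=\pm\ell_i(z)+\varepsilon(|z|\mp z\cdot z_i),\qquad q_0(z)=(1-R\delta^2)|z|.$$
Let $\Psi$ be the positively $1$-homogeneous function that equals $\max_{\sigma\delta^2}(q_0,q_1^+,q_1^-,\dots)$ on the unit sphere. The constants $\eta\le1$, $\varepsilon\le\frac12$, $R$ and $\sigma$ are chosen below, in this order and independently of $\delta$.

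**Convexity.** The function $\Psi$ is even and smooth away from $0$. It is an average of functions $\max_q(q+y_q|\cdot|)$ with $|y_q|\le\sigma\delta^2$. For small $\delta$, each $q-\varepsilon|\cdot|$ is convex, and hence so is $\Psi-\frac\varepsilon2|\cdot|$. In particular $\Psi$ is a norm.

**Closeness to the area.** Let $z$ be unit and simple. Put $z_0=z\cdot(e_1\wedge\dots\wedge e_m)$ and $r=(1-z_0^2)^{1/2}$. The coordinates of $z$ corresponding to minors of order one and two are $O(r)$ and $O(r^2)$. With $M$ independent of the parameters, and $\eta\le1/(16M)$, this gives
$$q_i^\pm(z)\le\varepsilon+(1-\varepsilon)|z_0|+M(\delta^2+\delta r+\eta r^2)\le1-\tfrac18r^2+M'\delta^2 .$$
Thus $\Psi=1+O(\delta^2)$ on unit simple vectors, and $\Psi=1-R\delta^2$ outside a region where $r=O(\delta)$. In that region each $q$ has gradient $O(\delta)$ and Hessian $O(1)$ along the manifold. The derivative bounds for $\max_{\sigma\delta^2}$ now give (3).

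**Stationarity.** We have $q_j^+(z_j)=1+O(\delta^2)$ and $q_i^-(z_j)=-1+2\varepsilon+O(\delta^2)$. For $i\ne j$,
$$q_j^+(z_j)-q_i^+(z_j)=\eta\delta^2\big(f_j-\phi_i(X_j)\big)-\varepsilon(1-z_i\cdot z_j)+O(\delta^3),$$
and $1-z_i\cdot z_j=O(\delta^2)$. By (2.3) we can take $\varepsilon$ small, $R$ large and $\sigma$ small so that $\Psi=q_j^+$ near $z_j$, for every $j$ and all small $\delta$. Then $\Psi$ and $\ell_j$ agree to first order at $z_j$.

Consequently $f=\Psi\circ z$ satisfies
$$\Theta_jDf(\delta X_j)=\eta\delta Y_j,\qquad\Theta_j\big(f(\delta X_j)I-\delta X_j^TDf(\delta X_j)\big)=I+\eta\delta^2T_j .$$
The fields $Y$ and $T$ are divergence free. So $\delta u$ satisfies (1.1) with $\Theta=\Theta_j$ on $\{Du=X_j\}$.

This proves (1). For (2), multiply $\Theta$ by $\lceil\delta^{-3}\rceil$. The result takes distinct integer values on the sets $\{Du=X_j\}$, and so it is not a.e. constant on any ball. ∎
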